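\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\Avg}{Avg}

\begin{document}

\title{The average rank of hyperelliptic Jacobians}
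\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field and $g$ a positive integer. We order all
curves $y^2=f(x)$ of genus $g$ over $k$, without any marked point, by the
size of the coefficients of $f$, and we show that the Mordell--Weil rank of
their Jacobians is bounded on average. Over $\Q$ the bound is $5/2$.
For the curves with points everywhere locally we show that the
$2$-Selmer group has average size at most $6$. The proof counts rational
points of bounded height on a Lagrangian Grassmannian, uniformly in a family
of twisted heights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a number field of degree $d$ and let $g\geq1$. Every double cover
of the projective line over $k$ of genus $g$ has an equation
\begin{equation}\label{curve}
C_f:\quad y^2=f(x)=a_0x^n+a_1x^{n-1}+\dots+a_n,\qquad n=2g+2,
\end{equation}
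with $f$ separable of degree $n$ and with coefficients in $\cO_k$. Write
$J_f$ for the Jacobian of $C_f$, and $\cF(X)$ for the set of those $f$ for which
all conjugates of all coefficients have modulus at most $X$. We are concerned with
the question whether the average of $\rank J_f(k)$ over $\cF(X)$ stays bounded as
$X$ tends to infinity.

For curves with a marked rational point much is known. Bhargava and Shankar
\cite{BS} proved that the $2$-Selmer group of elliptic curves over $\Q$ has
average size $3$. Bhargava and Gross \cite{BG} extended this to
hyperelliptic curves with a rational Weierstrass point. Shankar and Wang \cite{SW}
treated curves with a marked non-Weierstrass point, which amounts to taking
$a_0=1$ in \eqref{curve}. They obtained the upper bounds $6$ for the average size of the
Selmer group and $5/2$ for the average rank. Bhargava, Shankar and Wang
\cite{BSW} have recently carried these upper bounds over to global fields.

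Such curves are special. Bhargava \cite{Bh} showed that for $k=\Q$ and large $g$
most of the curves \eqref{curve} have no rational point at all. In the full family
\eqref{curve}, Bhargava, Gross and Wang \cite{BGW} bounded the average number of locally
soluble $2$-coverings of the torsor $\operatorname{Pic}^1(C_f)$. This controls
$\Sel_2(J_f)$ when such a covering exists, but says nothing about it otherwise.

The Selmer group itself was parametrized for arbitrary $a_0$ by Bhargava, Shankar and
Swaminathan \cite{BSS}; see also \cite{Sw}. They use integral orbits attached to the
monic polynomial $a_0^{n-1}f(x/a_0)$, and for locally soluble curves of genus one over
$\Q$, ordered by their invariants, they deduce the bound $6$. These monic
polynomials become very sparse as $a_0$ grows. To our knowledge the average rank in the
full family has not been bounded for any $g\geq2$, even for curves of genus two over $\Q$.

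Here we bound it for all $g$ and all $k$. We prove that
\begin{equation}\label{intro1}
\limsup_{X\to\infty}\ \Avg_{f\in\cF(X)}\rank J_f(k)\ \leq\
\begin{cases}5/2&\text{if }k=\Q,\\ 5/2+d&\text{in general.}\end{cases}
\end{equation}
For the subset $\cF_{\rm loc}(X)$ of those $f$ for which $C_f$ has a point over every
completion of $k$ we prove that
\begin{equation}\label{intro2}
\limsup_{X\to\infty}\ \Avg_{f\in\cF_{\rm loc}(X)}|\Sel_2(J_f)|\ \leq\ 6.
\end{equation}
The value $6$ is what the model of Poonen and Rains \cite{PR} predicts once the
Selmer element coming from $\operatorname{Pic}^1(C_f)$ is taken into account. We do
not prove the matching lower bound. For the family of all curves we bound the
average dimension of the Selmer group, but not its average size.

As in \cite{BG,SW,BSS}, a Selmer element gives a self-adjoint operator $\Theta$ on a
split quadratic space $V$, with characteristic polynomial $f/a_0$. The entries of
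$\Theta$ have denominators as large as $a_0$. Instead of clearing them we look at the
graph of $\Theta$. This is a Lagrangian subspace of $V\oplus V$, and its height is
comparable to the height of $f$. So we have to count rational points on a Lagrangian
Grassmannian up to the action of an orthogonal group. The number of points of height at
most $T$ on this variety has order $T^{n+1}$, which is also the order of the number of
polynomials.

We count the orbits by Bhargava's averaging method. Its use on a non-linear variety,
with an input from homogeneous dynamics, has a precedent in the work of Shankar, Siad and
Swaminathan \cite{SSS}. The main difficulty lies in the cusp, where the height is twisted
by a very skew lattice. The fact that $\Theta$ generates an \'etale algebra of degree $n$
keeps its graph away from the short vectors. (Conditions of this kind are turned into
bounds for successive minima in \cite[Section 9]{Wi}, and are used to cut off cusps in
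\cite{BG,SW}.) This confines the graph to certain Schubert cells, and we estimate the
number of points in each cell uniformly in the twist.

The paper is arranged as follows. Section \ref{secdef} fixes the notation and recalls
what we need about descent. In Section \ref{secmain} we state Theorem \ref{main} and derive
\eqref{intro1} and \eqref{intro2} from it. Section \ref{seccone} attaches to Selmer elements
orbits on the cone over the Lagrangian Grassmannian. Points on this cone are counted in
Section \ref{seccount} for a fixed height and in Section \ref{seccusp} for twisted heights.
The two estimates are combined in Section \ref{secorbits}, and Theorem \ref{main} is proved in
Section \ref{secproof}. The proof of one local lemma is deferred to the appendix.

\section{Definitions}\label{secdef}
Throughout we put
\[
m=g+1,\qquad n=2m,\qquad D=d(n+1).
\]
For a place $v$ of $k$ let $|\cdot|_v$ be the module of $k_v$, so that the product formula
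holds. For finite $v$ let $\cO_v$ be the valuation ring and $q_v$ the size of its residue
field. Let $\A$ be the ring of adeles. We fix Haar measures on the $k_v$ such that every
$\cO_v$, and also $\A/k$, has volume $1$. A real number $X>0$ is regarded as the idele equal
to $X$ at the infinite places and to $1$ elsewhere. Constants implied by $\ll$ may depend on
$k$, on $g$ and on any compact set or test function that has been fixed.

Let $U$ be the variety of polynomials $f$ as in \eqref{curve} with $a_0\Delta(f)\neq0$, where
$\Delta$ is the discriminant. We give $U(k_v)$ the measure $df=da_0\cdots da_n$. Put
$|f|_v=\max_i|a_i|_v$ and $\cB_v=\{f\in U(k_v);\,|f|_v\leq1\}$. For finite $v$ we call
$f\in\cB_v$ \emph{degenerate} if its reduction is a constant times a square. These $f$ have
volume at most $2q_v^{-m}$.

\begin{definition}
An \emph{admissible system} $\Sigma$ consists of non-empty sets $\Sigma_v$, open and closed
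in $\cB_v$, such that for almost all $v$ the set $\Sigma_v$ contains every non-degenerate
$f\in\cB_v$. We put
\[
\cF_\Sigma(X)=\{f\in U(k);\ X^{-1}f\in\Sigma_v\text{ for all }v\}.
\]
\end{definition}

The choice $\Sigma_v=\cB_v$ gives $\cF(X)$. The conditions $C_f(k_v)\neq\emptyset$ define an
admissible system by Weil's estimate and Hensel's lemma, and they give $\cF_{\rm loc}(X)$.

The squares have codimension $m\geq2$ in the space of polynomials. Ekedahl's sieve (see
\cite{PSt}, and \cite[Section 3]{BBL} for number fields) therefore gives
\begin{equation}\label{ekedahl}
\lim_{M\to\infty}\limsup_{X\to\infty}X^{-D}
|\{f\in\cF(X);\ f\text{ is degenerate at some $v$ with }q_v>M\}|=0.
\end{equation}
Consequently
\begin{equation}\label{density}
|\cF_\Sigma(X)|\sim X^D\prod_v\vol\Sigma_v,
\end{equation}
and the product is positive.

Now let $F$ be $k$ or one of its completions, and let $f\in U(F)$. Write
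$A=F[x]/(f)=F[\theta]$ and let $N$ be the norm from $A$ to $F$. Define
\[
H_f(F)=\frac{\{(\alpha,s)\in A^*\times F^*;\ N\alpha=s^2\}}
{\{(c\beta^2,\,c^mN\beta);\ c\in F^*,\ \beta\in A^*\}}.
\]
Let $\partial:J_f(F)\to H^1(F,J_f[2])$ be the Kummer map. Let $J_f^\circ(F)$ be the group of
those classes in $J_f(F)$ which contain an $F$-rational divisor. It is all of $J_f(F)$ if
$C_f$ has an $F$-rational divisor of odd degree. We use the following two facts, due to
Poonen and Schaefer \cite{PS} and, as regards the second coordinate $s$, to Stoll and van Luijk
\cite{SvL}.
\begin{enumerate}
\item[(D1)] The Galois module $J_f[2]$ is
$\{\beta\in A\otimes\overline F;\ \beta^2=1,\ N\beta=1\}/\{\pm1\}$. The kernel of the resulting
boundary map $\Upsilon:H^1(F,J_f[2])\to\Br(F)[2]$ is naturally isomorphic to $H_f(F)$.
\item[(D2)] The kernel of $\Upsilon\circ\partial$ is $J_f^\circ(F)$. If $\fd$ is an $F$-rational
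divisor of degree $0$ avoiding the zeros and poles of $y$, then $\partial[\fd]$ is the class of
$((x-\theta)(\fd),\,y(\fd))$.
\end{enumerate}
Here functions are evaluated multiplicatively on divisors. We call the elements of
$\partial J_f^\circ(k_v)\subseteq H_f(k_v)$ \emph{soluble}.

By (D2) the index of $J_f^\circ(k_v)$ in $J_f(k_v)$ is $2^{t_v(f)}$ with $t_v(f)\in\{0,1\}$. The
standard formula for the order of $J_f(k_v)/2J_f(k_v)$ gives
\begin{equation}\label{mass}
\frac{|\partial J_f^\circ(k_v)|}{|J_f[2](k_v)|}=|2|_v^{-g}\,2^{-t_v(f)}.
\end{equation}
If $f$ varies in a small open subset of $U(k_v)$, then Krasner's lemma identifies the algebras $A$,
and with them the modules $J_f[2]$. The image of $\partial$ is then locally constant: points of
$J_f(k_v)$ deform with $f$ and keep their classes, while the order of the image does not change.
Hence the set of soluble classes and the function $t_v$ are locally constant too.

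\begin{definition}
For $f\in U(k)$ let $\Sel^\circ(f)$ be the group of those elements of $\Sel_2(J_f)$ which are soluble
at every place.
\end{definition}

An element of $\Br(k)$ is determined by its local invariants, and these add up to zero. Thus
$\Sel^\circ(f)\subseteq H_f(k)$, and with $t(f)=\sum_vt_v(f)$ we have
\begin{equation}\label{index}
\dim_{\mathbb F_2}\Sel_2(J_f)\leq\dim_{\mathbb F_2}\Sel^\circ(f)+\max\{t(f)-1,0\}.
\end{equation}

\section{The main result}\label{secmain}
Both \eqref{intro1} and \eqref{intro2} come from the following estimate.

\begin{theorem}\label{main}
Let $k$ be a number field, let $g\geq1$ and let $\Sigma$ be an admissible system. Let $p_v$ be the
proportion, by volume, of those $f\in\Sigma_v$ with $t_v(f)=1$. Then
\[
\limsup_{X\to\infty}\ \Avg_{f\in\cF_\Sigma(X)}|\Sel^\circ(f)|\ \leq\
2+4\prod_v\Big(1-\frac{p_v}2\Big).
\]
\end{theorem}

If $C_f$ has points everywhere locally then $\Sel^\circ(f)=\Sel_2(J_f)$. So we obtain
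\eqref{intro2} in a slightly more general form.

\begin{corollary}\label{corsel}
Let $\Sigma$ be an admissible system with $C_f(k_v)\neq\emptyset$ for all $v$ and all
$f\in\Sigma_v$. Then
\[
\limsup_{X\to\infty}\ \Avg_{f\in\cF_\Sigma(X)}|\Sel_2(J_f)|\leq6.
\]
\end{corollary}

The rank is at most the dimension of the Selmer group, so the next corollary contains
\eqref{intro1}.

\begin{corollary}\label{corrank}
The upper limit of the average of $\dim_{\mathbb F_2}\Sel_2(J_f)$ over $\cF(X)$ is at most
$5/2+d$. For $k=\Q$ it is at most $5/2$.
\end{corollary}

\begin{proof}
Take $\Sigma_v=\cB_v$. We first estimate $p=\sum_vp_v$. Let $v$ be finite. Suppose that $f$ is
non-degenerate, or that $q_v$ is odd and $f$ reduces to a non-zero square. Then the reduction of
$y^2=f(x)$ has smooth points over all large extensions of the residue field. By Hensel's lemma $C_f$
has a point of odd degree over $k_v$, so $t_v(f)=0$. At most $q_v^{m+1}$ residue classes remain,
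whence $p_v\leq q_v^{-m}\leq q_v^{-2}$. At a real place $t_v(f)=1$ forces $a_0<0$ and $a_n<0$, so
$p_v\leq1/4$. At a complex place $p_v=0$. The sum of the inverse squares of the primes is less
than $0.46$, and we get $p<0.71d$.

Next let $S$ be a finite set of places containing the infinite ones, and put
$t_S=\sum_{v\in S}t_v$. If $q_v\leq X^d$, each residue class at $v$ contains $\ll X^Dq_v^{-n-1}$
elements of $\cF(X)$. Hence these places contribute $\ll\sum_{v\notin S}q_v^{-2}$ to the average of
$t-t_S$. A given $f\in\cF(X)$ is degenerate at only $O(1)$ places with $q_v>X^d$, because they divide
$\Delta(f)$. By \eqref{ekedahl} such places contribute $o(1)$. The functions $t_v$ with $v\in S$ are
asymptotically independent on $\cF(X)$, with means $p_v$. Moreover
\[
\max\{t-1,0\}\leq\min\Big\{t_S,\binom{t_S}2\Big\}+(t-t_S).
\]
Letting $S$ grow, we see that the average of the left-hand side has upper limit at most
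$\min\{p,p^2/2\}$.

Finally $r\leq1+2^r/4$ for every integer $r\geq0$. By \eqref{index} and Theorem \ref{main} the upper
limit in the corollary is at most
\[
\frac32+e^{-p/2}+\min\Big\{p,\frac{p^2}2\Big\}.
\]
This is at most $5/2+p$. It is also at most $5/2-p/2+5p^2/8$, which does not exceed $5/2$ when
$p\leq4/5$.
\end{proof}

\section{The Lagrangian cone}\label{seccone}
Let $V$ have basis $e_1,\dots,e_n$ and the symmetric form with $\langle e_i,e_j\rangle=1$ for
$i+j=n+1$ and $\langle e_i,e_j\rangle=0$ otherwise. A similitude of $V$ with multiplier $\mu$ is
\emph{proper} if its determinant is $\mu^m$. Let $G$ be the group of proper similitudes modulo
scalars. It is the split adjoint group of type $\mathsf D_m$, and its Tamagawa number is $4$
\cite{We,On}. The exchange of $e_m$ and $e_{m+1}$ is an improper isometry, which we denote by $\iota$.

On $W=V\oplus V$ we have the symplectic form
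$((z,w),(z',w'))\mapsto\langle z,w'\rangle-\langle w,z'\rangle$. Let $Y\subseteq\bigwedge^nW$ be the
variety of non-zero Pl\"ucker vectors of Lagrangian subspaces. A similitude $\gamma$ acts on $Y$ by
$(\det\gamma)^{-1}\bigwedge^n(\gamma\oplus\gamma)$, and this defines an action of $G$. The linear map
\[
\pi:\ (z_1,w_1)\wedge\dots\wedge(z_n,w_n)\longmapsto\det(xz_1-w_1,\dots,xz_n-w_n)
\]
is $G$-invariant. The points of $Y^\circ=Y\cap\pi^{-1}(U)$ are the vectors
\begin{equation}\label{chart}
\xi=a_0\,(e_1,\Theta e_1)\wedge\dots\wedge(e_n,\Theta e_n)
\end{equation}
with $a_0\neq0$ and $\Theta$ self-adjoint with distinct eigenvalues. We have
$\pi(\xi)=a_0\det(x-\Theta)$, and $G$ acts by conjugation on $\Theta$.

The next construction is that of \cite{BG,SW}. Let $F$, $f$ and $A$ be as in Section \ref{secdef}, and
let
\[
\ell(z)=a_0\Tr_{A/F}\big(z/f'(\theta)\big).
\]
This is the coefficient of $\theta^{n-1}$ when $z$ is written in the basis
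$1,\theta,\dots,\theta^{n-1}$. For a pair $(\alpha,s)$ with $N\alpha=s^2$ let $V_\alpha$ be the space $A$
with the form $\ell(\alpha zw)$. Its Gram determinant in this basis is $(-1)^ms^2$.

Suppose $V_\alpha$ is split. A similitude $\varphi:V_\alpha\to V\otimes F$ with multiplier $\mu$ then exists
and has determinant $\pm\mu^ms$. Composing with $\iota$ if necessary, we may assume that the sign is $+$. Now
$\varphi$ is unique up to a proper similitude. Thus $\Theta=\varphi\theta\varphi^{-1}$ and \eqref{chart}
determine a $G(F)$-orbit above $f$.

\begin{lemma}\label{orbits}
Two pairs with split $V_\alpha$ give the same orbit if and only if they have the same class in $H_f(F)$.
The stabilizers in these orbits are isomorphic to $J_f[2](F)$.
\end{lemma}

\begin{proof}
The pairs $(\alpha,s)$ and $(\alpha',s')$ give the same orbit exactly when $\varphi$ and $\varphi'$ can be
chosen such that $\varphi'^{-1}\varphi$ commutes with $\theta$. This means that $\varphi'^{-1}\varphi$ is
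multiplication by some $\beta\in A^*$. Comparing forms and determinants, the condition becomes
$\alpha=c\beta^2\alpha'$ and $s=c^mN(\beta)s'$ with $c=\mu'/\mu$. In the same way the stabilizer is the group
of $\beta\in A^*$ with $\beta^2=c\in F^*$ and $N\beta=c^m$, taken modulo $F^*$. By (D1) and Hilbert's
Theorem 90 this is $J_f[2](F)$.
\end{proof}

\begin{lemma}\label{split}
If $\alpha=(x-\theta)(\fd)$ with $\fd$ as in {\rm(D2)}, then $V_\alpha$ is split.
\end{lemma}

\begin{proof}
We use Scharlau's reciprocity law \cite[Chapter 6, \S3]{Sch}. Given a quadratic form over $F(x)$, take its
second residue at each monic irreducible polynomial $P$ and transfer it from $F[x]/(P)$ to $F$ by
$z\mapsto\Tr(z/P')$. If the second residue at infinity vanishes, the law says that these forms add up to zero
in the Witt group of $F$.

Let $\rho\in F(x)$ be the quotient of monic polynomials whose divisor is the image of $\fd$ on the line. It has
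degree $0$, and $\rho(\theta)=\alpha$. Consider the diagonal form with coefficients $\rho$ and $-\rho f$. Both
have even order at infinity. If $\rho$ has odd order at $P$, then $P$ splits in $C_f$. So $f$ is a non-zero square
modulo $P$, and the residue at $P$ is hyperbolic. There remain the factors $P$ of $f$, where the residue is the form
with coefficient $-\rho f/P$. Since $f'\equiv(f/P)P'$ modulo $P$, their transfers add up to
$-\Tr_{A/F}(\alpha z^2/f'(\theta))$. This is a multiple of the form of $V_\alpha$, which is therefore split.
\end{proof}

Thus every soluble class has an orbit, and we call the points of these orbits soluble as well. Multiplication by a
positive real number at an infinite place preserves solubility. By the Hasse--Minkowski theorem and Lemma \ref{orbits},
the group $\Sel^\circ(f)$ injects into the set of $G(k)$-orbits above $f$ which are soluble everywhere.

Let $\|\xi\|_v$ be the maximum of $|\cdot|_v$ on the Pl\"ucker coordinates of $\xi$. Let $S_0$ consist of the infinite
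places, the places above $2$ and the places with $q_v\leq n$.

\begin{lemma}\label{small}
There are constants $C_v\geq1$, with $C_v=1$ for $v\notin S_0$, with the following property. Let $f\in U(k_v)$ and let
$h\in H_f(k_v)$ be soluble. Then the orbit of $h$ contains a point $\xi$ with $\|\xi\|_v\leq C_v|f|_v$ in each of the cases
\begin{enumerate}
\item[(a)] $v$ is infinite;
\item[(b)] $v$ is finite and $h$ is trivial;
\item[(c)] $v\notin S_0$ and $|f|_v=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is proved in the appendix.
\end{proof}

We turn to measures. The group $\Sp(W)$ acts transitively on $Y(F)$, and $\Sp(W)(\cO_v)$ acts transitively on
$Y(\cO_v)=\{\xi\in Y(k_v);\,\|\xi\|_v=1\}$. The stabilizer of $\xi_0=(e_1,0)\wedge\dots\wedge(e_n,0)$ is
$Q=\SL_n\ltimes Q_u$ with $Q_u$ a vector group. As $Q$ has no non-trivial characters, $Y$ carries an invariant volume
form $d\xi$.

In the coordinates \eqref{chart} this form is invariant under translations of $\Theta$ and homogeneous in $a_0$. It is also
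invariant under $(z,w)\mapsto(cz,c^{-1}w)$, which sends $(a_0,\Theta)$ to $(c^na_0,c^{-2}\Theta)$. Hence we may take
\[
d\xi=a_0^n\,da_0\,d\Theta .
\]
This form is $G$-invariant too. It defines the Tamagawa measure on $Y(\A)$, which is multiplied by $X^D$ under
$\xi\mapsto X\xi$. We also fix an invariant volume form $d\gamma$ on $G$. Counting points over the residue fields shows that
$G(\cO_v)$ and $Y(\cO_v)$ have volume $1+O(q_v^{-2})$. By homogeneity the same holds for
$\{\xi\in Y(k_v);\,\|\xi\|_v\leq1\}$.

\begin{lemma}\label{testfn}
There is a $\kappa\in k^*$ with the following property. Let $K\subseteq U(k_v)$ be compact and let $\varepsilon>0$. Then there is
a continuous function $\Phi_v\geq0$ on $Y^\circ(k_v)$ with compact support such that
$\int_{G(k_v)}\Phi_v(\gamma\xi)\,d\gamma\geq1$ for every soluble $\xi$ above $K$, and
\[
\int\Phi_v\,d\xi\leq|\kappa|_v\,|2|_v^{-g}\int_K2^{-t_v(f)}\,df+\varepsilon.
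\]
\end{lemma}

\begin{proof}
Put $c_i=a_i/a_0$, so that $df=a_0^n\,da_0\,dc_1\cdots dc_n$. Over $\overline k$ write
$\Theta=\gamma\operatorname{diag}(\theta_1,\dots,\theta_n)\gamma^{-1}$ with respect to an orthonormal basis. Up to non-zero
constants we have
\[
d\Theta=\prod_{i<j}(\theta_i-\theta_j)\,d\theta_1\cdots d\theta_n\,d\gamma,\qquad
dc_1\cdots dc_n=\prod_{i<j}(\theta_i-\theta_j)\,d\theta_1\cdots d\theta_n .
\]
So on every fibre of $Y^\circ\to U$ the quotient $d\xi/df$ pulls back to $\kappa\,d\gamma$, with one and the same constant
$\kappa\in k^*$.

This fibration is locally trivial over $k_v$. Indeed, for $f$ near $f_0$ there is a polynomial $P_f$ close to $x$, depending
continuously on $f$, which maps the roots of $f_0$ to those of $f$. Then $\Theta\mapsto P_f(\Theta)$ identifies the fibres
equivariantly. It respects the classes in $H_f(k_v)$, and hence solubility.

On each soluble orbit above $f_0$ choose a non-negative continuous function with compact support whose integral over $G(k_v)$ is $1$.
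By Lemma \ref{orbits} its integral over the orbit is $|\kappa|_v/|J_{f_0}[2](k_v)|$. We add these functions and transport the sum to the
nearby fibres. Then we patch by a partition of unity on $K$ supported in a small neighbourhood of $K$. The bound follows from \eqref{mass}.
\end{proof}

\section{Counting on the cone}\label{seccount}
For $\xi\in Y(\A)$ put $\|\xi\|=\prod_v\|\xi\|_v$. If $L$ is a Lagrangian subspace defined over $k$ with Pl\"ucker vector $\xi_L$, then
$\|\xi_L\|$ is its height. The Lagrangian Grassmannian has Picard number one and anticanonical bundle $\cO(n+1)$. The theorem of Franke, Manin
and Tschinkel \cite{FMT} on flag varieties therefore gives
\begin{equation}\label{fmt}
|\{L;\ \|\xi_L\|\leq T\}|\ll T^{n+1}\qquad(T>0).
\end{equation}
The first lemma passes from subspaces to vectors.

\begin{lemma}\label{scalars}
Let $\cK\subseteq\bigwedge^nW\otimes\A$ be compact and let $\gamma\in G(\A)$. Let $\mathcal L$ be a set of rational Lagrangian subspaces such
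that, for every $T>0$, at most $cT^{n+1}$ of them satisfy $\|\gamma\xi_L\|\leq T$. Then for $X>0$ and $\varepsilon>0$ the number of their
Pl\"ucker vectors $\xi\in Y(k)$ with
\[
X^{-1}\gamma\xi\in\cK,\qquad \|X^{-1}\gamma\xi\|\leq\varepsilon
\]
is $\ll c\min\{\varepsilon,1\}^nX^D$. The implied constant does not depend on $\gamma$ or $\mathcal L$.
\end{lemma}

\begin{proof}
The function $\|\cdot\|$ is bounded on $\cK$, so we may assume $\varepsilon\ll1$. Consider those $L$ with
$\eta/2<\|X^{-1}\gamma\xi_L\|\leq\eta$. There are at most $c\eta^{n+1}X^D$ of them. For each one, the $b\in k^*$ with
$X^{-1}\gamma b\xi_L\in\cK$ lie in an adelic box whose radii have product $\ll1/\eta$. So there are $\ll1/\eta$ such $b$. Now sum over
$\eta=\varepsilon,\varepsilon/2,\varepsilon/4,\dots$.
\end{proof}

By a \emph{test function} we mean a bounded, non-negative, upper semicontinuous function on $\bigwedge^nW\otimes\A$ with compact support.
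The proof of the next proposition follows the unfolding method of \cite{DRS,EM}.

\begin{proposition}\label{cone}
For every test function $\Phi$ we have
\[
\limsup_{X\to\infty}X^{-D}\sum_{\xi\in Y(k)}\Phi(X^{-1}\xi)\leq\int_{Y(\A)}\Phi\,d\xi .
\]
\end{proposition}

\begin{proof}
By \eqref{fmt} and Lemma \ref{scalars} the terms with $\|X^{-1}\xi\|\leq\varepsilon$ contribute $O(\varepsilon^n)$. The points of $Y(\A)$ in the
support of $\Phi$ with $\|\cdot\|\geq\varepsilon$ form a compact subset of $Y(\A)$. Approximating from above, we may thus assume that $\Phi$ is a
continuous function on $Y(\A)$ with compact support.

Write $\mathcal G=\Sp(W)$. Both $\mathcal G$ and $Q$ have Tamagawa number $1$ \cite{We}. For a function $\Psi$ of the same kind as $\Phi$ put
\[
F_X(\sigma)=X^{-D}\sum_{\xi\in Y(k)}\Psi(X^{-1}\sigma\xi),\qquad\sigma\in\mathcal G(\A)/\mathcal G(k).
\]
Let $\tau_X\in\mathcal G(\A)$ act as $(z,w)\mapsto(X^{1/n}z,X^{-1/n}w)$ at the infinite places and trivially elsewhere. It normalizes $Q$, and
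$\tau_X\xi_0=X\xi_0$. Let $\psi$ be continuous with compact support on $\mathcal G(\A)/\mathcal G(k)$. Unfolding the sum and replacing $\sigma$ by
$\sigma\tau_X$ gives
\begin{equation}\label{unfold}
\int F_X\psi=\int_{\mathcal G(\A)/Q(\A)}\Psi(\sigma\xi_0)\int_{Q(\A)/Q(k)}\psi(\sigma\tau_Xq)\,dq\,d\sigma .
\end{equation}

We claim that the inner integral tends to $\int\psi$ for every $\sigma$. By approximation we may assume that $\psi(\sigma\,\cdot)$ is left invariant
under a compact open subgroup of the finite adelic points. By strong approximation it is then a function on the quotient of $\mathcal G(k\otimes\R)$
by an irreducible lattice. There the flow $\tau_X$ is mixing, and its expanding horospherical subgroup is $Q_u(k\otimes\R)$. Hence the translates by
$\tau_X$ of a ball in any orbit of this subgroup become equidistributed \cite[Proposition 2.2.1]{KM}. The probability measure $dq$ is invariant under
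$Q_u(k\otimes\R)$, so the claim follows by dominated convergence.

Thus \eqref{unfold} tends to $\int\Psi\int\psi$. Given $\varepsilon>0$, choose $\Psi$ with $\int\Psi\leq\int\Phi+\varepsilon$ such that
$\Psi(\sigma\xi)\geq\Phi(\xi)$ for all $\xi$ and all $\sigma$ in a neighbourhood of the identity. Take $\psi\geq0$ with integral $1$, supported in the image
of this neighbourhood. Since $\sigma$ commutes with $X^{-1}$, we get $X^{-D}\sum\Phi(X^{-1}\xi)\leq\int F_X\psi$, and the proposition follows.
\end{proof}

\section{Estimates in the cusp}\label{seccusp}
For a subspace $E$ of $V$ and an operator $\Theta$ write $E'=\{z\in E;\ \Theta z\in E\}$. Let $E_i$ be the span of $e_1,\dots,e_i$.

\begin{definition}
A point \eqref{chart} of $Y^\circ(k)$ is \emph{ordinary} if $\dim E'\leq m-2$ for every totally isotropic subspace $E$ of dimension $m$ defined over $k$.
\end{definition}

This property depends only on the graph of $\Theta$, which we then also call ordinary. It is preserved by $G(k)$ and by $\iota$.

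\begin{lemma}\label{flag}
\begin{enumerate}
\item[(a)] For every point of $Y^\circ(k)$ and $0<i<n$ we have $\dim E_i'\leq i-1$.
\item[(b)] At most two elements of $\Sel^\circ(f)$ have orbits which are not ordinary.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvectors of $\Theta$ form an orthogonal basis over $\overline k$, so none of them is isotropic. Hence no non-zero totally isotropic subspace is
$\Theta$-stable. If $E_i$ were stable, then so would be $E_i^\perp=E_{n-i}$, and one of these two is totally isotropic. This proves (a).

Now let $E$ be totally isotropic of dimension $r\geq1$ with $\dim E'\geq r-1$. We show by induction that $E$ has a basis
$z,\Theta z,\dots,\Theta^{r-1}z$. Let $r\geq2$. As $E$ is not stable we have $\dim E'=r-1$. The space $(E')'$ is the kernel of the map $E'\to E/E'$
induced by $\Theta$, so the induction hypothesis applies to $E'$. As $E'$ is not stable either, $E=E'+\Theta E'$, and this gives the required basis.

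Suppose the orbit of $(\alpha,s)$ is not ordinary. Then some $\beta\neq0$ in $A$ has the property that $\beta,\theta\beta,\dots,\theta^{m-1}\beta$ span a totally
isotropic subspace of $V_\alpha$. So $\ell(\alpha\beta^2\theta^j)=0$ for $0\leq j\leq n-2$, which means $\alpha\beta^2\in k$. Since $A$ is reduced,
$\alpha\beta^2\neq0$. Hence $\beta\in A^*$, and $(\alpha,s)$ has the class of $(1,1)$ or of $(1,-1)$.
\end{proof}

Let $\Lambda$ be the set of vectors $\lambda=(\lambda_1,\dots,\lambda_n)$ of integral powers of $2$ with
\[
\lambda_1\leq\dots\leq\lambda_n,\qquad\lambda_i\lambda_{n+1-i}=1.
\]
They play the part of the successive minima of a self-dual lattice. Let $a_\lambda\in G(\A)$ be $\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ at the infinite
places and the identity elsewhere. Put
\[
\delta(\lambda)=\prod_{i<j,\ i+j\leq n}(\lambda_i\lambda_j)^{-1}.
\]

We order the basis of $W$ by $w_{2i-1}=(e_i,0)$ and $w_{2i}=(0,e_i)$, and we put $\nu_{2i-1}=\nu_{2i}=\lambda_i$. Then $w_r$ pairs non-trivially only with
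$w_{2n+1-r}$, and $\nu_r\nu_{2n+1-r}=1$. Let $W_r$ be the span of $w_1,\dots,w_r$. The \emph{type} of a Lagrangian subspace $L$ is the set $I$ of those $r$ with
$L\cap W_r\neq L\cap W_{r-1}$. It contains exactly one member of each pair $\{r,2n+1-r\}$.

\begin{lemma}\label{cell}
For $\lambda\in\Lambda$ and $T>0$ the number of rational Lagrangian subspaces $L$ of type $I$ with $\|a_\lambda\xi_L\|\leq T$ is
\[
\ll T^{n+1}\prod_{r,s\in I,\ r\leq s}\max\{1,(\nu_r\nu_s)^{-1}\}^d .
\]
\end{lemma}

\begin{proof}
The argument is the one used to compute the constant term of an Eisenstein series. The subspaces of type $I$ form a Schubert cell, which has the following
description. Let $Z$ be the space of symmetric matrices $z=(z_{rs})_{r,s\in I}$ with $z_{rs}=0$ unless $r+s>2n+1$. Let $u(z)\in\Sp(W)$ fix $w_r$ for $r\notin I$, and
let
\[
u(z)w_r=w_r+\sum_{s\in I}(-1)^sz_{rs}\,w_{2n+1-s}\qquad(r\in I).
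\]
Then $u(z+z')=u(z)u(z')$. With $w_I=\bigwedge_{r\in I}w_r$, the vectors $u(z)w_I$ for $z\in Z(k)$ represent each rational subspace of type $I$ exactly once.

Let $N_\lambda(T)$ be the number of $z\in Z(k)$ with $\|a_\lambda u(z)w_I\|\leq T$. Let $M_\lambda(T)$ be the volume of the set of $z\in Z(\A)$ satisfying the same
inequality. We write $N_1$ and $M_1$ when all $\lambda_i$ are $1$. We have $a_\lambda u(z)a_\lambda^{-1}=u(z^\lambda)$, where $z^\lambda$ is obtained from $z$ by dividing the
infinite components of $z_{rs}$ by $\nu_r\nu_s$. For $r+s>2n+1$ we have $\nu_r\nu_s\geq1$.

So if $\omega$ lies in a fixed relatively compact fundamental domain for $Z(\A)/Z(k)$, then $u(\omega^\lambda)$ lies in a compact set independent of $\lambda$. Hence replacing $z$ by
$z+\omega$ changes $\|a_\lambda u(z)w_I\|$ by at most a fixed factor $C$. Together with \eqref{fmt} this gives
\[
N_\lambda(T)\leq M_\lambda(CT),\qquad M_1(T)\leq N_1(CT)\ll T^{n+1}.
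\]
Put $\nu_I=\prod_{r\in I}\nu_r$. Then $\|a_\lambda u(z)w_I\|=\nu_I^d\,\|u(z^\lambda)w_I\|$, and the substitution $z\mapsto z^\lambda$ shows that
\[
M_\lambda(T)=M_1(T/\nu_I^d)\prod_{r\leq s,\ r+s>2n+1}(\nu_r\nu_s)^d ,
\]
where $r$ and $s$ run over $I$. Finally $\nu_I^{n+1}=\prod_{r\leq s}\nu_r\nu_s$, and $\nu_r\nu_s\leq1$ for $r+s<2n+1$. The lemma follows.
\end{proof}

\begin{proposition}\label{cusp}
For $\lambda\in\Lambda$ and $T>0$ the number of ordinary subspaces $L$ with $\|a_\lambda\xi_L\|\leq T$ is
\[
\ll\big(\lambda_1^2\,\delta(\lambda)\big)^d\,T^{n+1}.
\]
\end{proposition}

\begin{proof}
Let $I=\{r_1<\dots<r_n\}$ be the type of an ordinary $L$, and put $\mu_i=\nu_{r_i}$. Since $L$ is the graph of $\Theta$, we have $\dim(L\cap W_{2i})=\dim E_i'$. Lemma
\ref{flag}(a) gives $r_i>2i$ for $i<n$, and ordinarity applied to $E_m$ gives $r_{m-1}>2m$. Therefore
\[
\mu_i\geq\lambda_{i+1}\quad(i<n),\qquad\mu_n=\lambda_n,\qquad\mu_{m-1}\geq\lambda_{m+1}\geq1 .
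\]
Consider the product of $\max\{1,(\mu_i\mu_j)^{-1}\}$ over $i\leq j$. The factors with $j=n$ and the factor with $i=j=m-1$ are equal to $1$. In the others we replace $\mu_i\mu_j$ by
$\lambda_{i+1}\lambda_{j+1}$. So the product is at most
\[
\prod_{2\leq i<j,\ i+j\leq n}(\lambda_i\lambda_j)^{-1}\prod_{i=2}^{m-1}\lambda_i^{-2}
=\delta(\lambda)\prod_{j=2}^{n-1}(\lambda_1\lambda_j)\prod_{i=2}^{m-1}\lambda_i^{-2}.
\]
As $\lambda_2\cdots\lambda_{n-1}=1$, this is at most $\delta(\lambda)\lambda_1^{n-2}\lambda_1^{-2(m-2)}=\delta(\lambda)\lambda_1^2$. It remains to apply Lemma \ref{cell} and to sum over the
finitely many types.
\end{proof}

\section{Counting orbits}\label{secorbits}
For a test function $\Phi$ and $X>0$ we define
\[
\mathcal N_\Phi(X)=\sum_\xi\frac1{|G_\xi(k)|}\int_{G(\A)}\Phi(X^{-1}\gamma\xi)\,d\gamma .
\]
Here $\xi$ runs over representatives of the ordinary $G(k)$-orbits, and $G_\xi$ is the stabilizer of $\xi$. Note that $|G_\xi(k)|\leq2^n$.

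\begin{proposition}\label{count}
We have $\mathcal N_\Phi(X)\ll X^D$ for all $X>0$, and
\[
\limsup_{X\to\infty}X^{-D}\mathcal N_\Phi(X)\leq4\int_{Y(\A)}\Phi\,d\xi .
\]
\end{proposition}

\begin{proof}
The quantity $X^{-D}\mathcal N_\Phi(X)$ is the integral over $G(\A)/G(k)$ of
\[
F_X(\gamma)=X^{-D}\sum_{\xi\text{ ordinary}}\Phi(X^{-1}\gamma\xi).
\]
By Proposition \ref{cone} we have $\limsup F_X(\gamma)\leq\int\Phi$ for each $\gamma$, and $G(\A)/G(k)$ has volume $4$. By Fatou's lemma it suffices to bound $F_X$ by an integrable function
independent of $X$.

Reduction theory \cite{Go} provides a compact set $\Omega\subseteq G(\A)$ such that $G(\A)/G(k)$ is covered by the images of the sets $\Omega a_\lambda$ and $\Omega\,\iota a_\lambda\iota$ with
$\lambda\in\Lambda$. Conjugation by $\iota$ turns sets of the second kind into sets of the first kind, so we consider only the first. On $\Omega a_\lambda$, Proposition \ref{cusp} and Lemma
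\ref{scalars} give
\[
F_X\ll\big(\lambda_1^2\,\delta(\lambda)\big)^d .
\]

Next we estimate the volume of the image of $\Omega a_\lambda$. The positive root subgroups of $G$ consist of the maps
\[
z\mapsto z+c\big(\langle z,e_j\rangle e_i-\langle z,e_i\rangle e_j\big)\qquad(i<j,\ i+j\leq n).
\]
Conjugation by $a_\lambda$ multiplies $c$ by $\lambda_i\lambda_j\leq1$ at the infinite places. Take one such map for each pair $(i,j)$, with $c\in\cO_k$ having all conjugates of modulus at most
$(\lambda_i\lambda_j)^{-1}$, and multiply them in a fixed order. We obtain $\gg\delta(\lambda)^d$ distinct elements $u\in G(k)$ for which $a_\lambda ua_\lambda^{-1}$ lies in a fixed compact set
$\Omega'$. So every point in the image of $\Omega a_\lambda$ has $\gg\delta(\lambda)^d$ preimages in $\Omega\Omega'a_\lambda$. The volume of the latter set does not depend on $\lambda$. Hence the image has
volume $\ll\delta(\lambda)^{-d}$.

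It remains to note that $\sum_{\lambda\in\Lambda}\lambda_1^{2d}$ converges, since at most $(j+1)^{m-1}$ elements of $\Lambda$ have $\lambda_1=2^{-j}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}
We first discard the polynomials with large content and those which lie close to the hypersurface $a_0\Delta=0$ at a given place.

For $f\in U(k)$ let $R(f)$ be the number of ordinary $G(k)$-orbits above $f$ such that, for every $v$, the corresponding $G(k_v)$-orbit contains a point with $\|\xi\|_v\leq C_v|f|_v$. Clearly
$R(bf)=R(f)$ for $b\in k^*$. For $f\in\cF(X)$ let $\fc_f$ be the ideal generated by the coefficients, and let $\omega(\fc_f)$ be the number of its prime divisors.

Consider the elements of $\Sel^\circ(f)$ which are trivial at the finite places of $S_0$ and at the places dividing $\fc_f$. By \eqref{mass} they form a subgroup of index $\ll2^{n\omega(\fc_f)}$. Lemma
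\ref{small} applies to them at every place. Using Lemma \ref{flag}(b) we conclude that
\begin{equation}\label{crude}
|\Sel^\circ(f)|\ll2^{n\omega(\fc_f)}\big(1+R(f)\big).
\end{equation}

Let $\cK$ be the set of adelic vectors with $\|\xi\|_v\leq C_v$ for all $v$. Let $\Omega_0$ be a compact neighbourhood of the identity in $G(\A)$, and let $\Phi_0$ be the characteristic function of
$\Omega_0\cK$. For $f\in\cF(X)$, each orbit counted by $R(f)$ contributes at least $2^{-n}\vol\Omega_0$ to $\mathcal N_{\Phi_0}(X)$. So Proposition \ref{count} gives
\[
\sum_{f\in\cF(X)}\big(1+R(f)\big)\ll X^D\qquad(X>0).
\]
For a non-zero ideal $\fc$, Minkowski's theorem provides a non-zero $b\in\fc^{-1}$ whose conjugates are all $\ll N\fc^{-1/d}$. Replacing $f$ by $bf$, we see that the part of the last sum with $\fc_f=\fc$ is
$\ll X^DN\fc^{-n-1}$. With \eqref{crude} this yields
\begin{equation}\label{tail1}
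\sum_{f\in\cF(X),\ N\fc_f>M}|\Sel^\circ(f)|\ll X^D\sum_{N\fc>M}\frac{2^{n\omega(\fc)}}{N\fc^{n+1}}\ll\frac{X^D}M .
\end{equation}

Now fix $M$ and a place $v$. Let $\cF_{v,\eta}(X)$ be the set of $f\in\cF(X)$ with $N\fc_f\leq M$ and $|(a_0\Delta)(X^{-1}f)|_v\leq\eta$. Multiply $\Phi_0$ by the characteristic function of the closed set
$|(a_0\Delta)(\pi(\xi))|_v\leq\eta$. We get a test function whose integral tends to $0$ with $\eta$, because the complement of $Y^\circ(k_v)$ in $Y(k_v)$ has measure zero. The upper density of $\cF_{v,\eta}(X)$
also tends to $0$. So \eqref{crude} and Proposition \ref{count} give
\begin{equation}\label{tail2}
\lim_{\eta\to0}\limsup_{X\to\infty}X^{-D}\sum_{f\in\cF_{v,\eta}(X)}|\Sel^\circ(f)|=0 .
\end{equation}

We come to the main term. Let $S$ consist of the infinite places and the places with $q_v\leq M$. We take $M$ so large that $S$ contains $S_0$ and all $v$ with $|\kappa|_v\neq1$. For $v\in S$ the set
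\[
K_v=\{f\in\Sigma_v;\ |a_0\Delta(f)|_v\geq\eta\}
\]
is compact. Let $\cF^*(X)$ be the set of $f\in\cF_\Sigma(X)$ with $N\fc_f\leq M$ and $X^{-1}f\in K_v$ for all $v\in S$. These $f$ satisfy $|f|_v=1$ for $v\notin S$. Let $s(f)$ be the number of elements of
$\Sel^\circ(f)$ with ordinary orbit, so that $|\Sel^\circ(f)|\leq2+s(f)$.

For $v\in S$ let $\Phi_v$ be the function attached to $K_v$ by Lemma \ref{testfn}, extended by zero. For $v\notin S$ let $\Phi_v$ be the characteristic function of $\|\xi\|_v\leq1$ divided by $\vol G(\cO_v)$.
Then $\Phi=\prod_v\Phi_v$ is a test function. By Lemmas \ref{orbits}, \ref{small}(c) and \ref{testfn}, each orbit counted by $s(f)$ with $f\in\cF^*(X)$ contributes at least $1/|J_f[2](k)|$ to $\mathcal N_\Phi(X)$.

By the product formula $\prod_{v\in S}|\kappa|_v|2|_v^{-g}=1$. The places outside $S$ contribute a factor $1+O(1/M)$ to $\int\Phi$. We apply Proposition \ref{count} and let the $\varepsilon$ of Lemma \ref{testfn}
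tend to zero. This gives
\begin{equation}\label{weighted}
\limsup_{X\to\infty}X^{-D}\sum_{f\in\cF^*(X)}\frac{s(f)}{|J_f[2](k)|}
\leq\big(4+O(1/M)\big)\prod_{v\in S}\Big(1-\frac{p_v}2\Big)\vol\Sigma_v .
\end{equation}

It remains to remove the weights. If $J_f[2](k)\neq0$, then $X^{-1}f$ lies for every $v$ in the open and closed subset $\cB_v'$ of $\cB_v$ on which $J_f[2](k_v)\neq0$. The same argument with $K_v\cap\cB_v'$ in place of
$K_v$ shows that
\begin{equation}\label{torsion}
\limsup_{X\to\infty}X^{-D}\sum_{f\in\cF^*(X),\ J_f[2](k)\neq0}s(f)\ll\prod_{v\in S}\vol\cB_v' .
\end{equation}
Suppose that $f$ reduces at $v$ to the product of a linear polynomial and an irreducible polynomial of degree $n-1$. Then Frobenius has odd order on the roots, and the only stable subsets of even size are the empty set and the set
of all roots. By (D1) we get $J_f[2](k_v)=0$. The volume of these $f$ tends to $1/(n-1)$ as $q_v$ grows. Hence the right-hand side of \eqref{torsion} tends to zero as $M$ tends to infinity.

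We now add up \eqref{tail1}, \eqref{tail2} for $v\in S$, \eqref{weighted} and \eqref{torsion}. Letting first $\eta$ tend to zero and then $M$ tend to infinity, and using \eqref{density}, we arrive at
\[
\limsup_{X\to\infty}X^{-D}\sum_{f\in\cF_\Sigma(X)}|\Sel^\circ(f)|
\leq\Big(2+4\prod_v\Big(1-\frac{p_v}2\Big)\Big)\prod_v\vol\Sigma_v .
\]
Dividing by the density in \eqref{density} proves Theorem \ref{main}.

\appendix
\section{Proof of Lemma \ref{small}}
Write $F=k_v$ and let $h$ be the class of $(\alpha,s)$. Since $\iota$ preserves $\|\cdot\|_v$, we may use any similitude $V_\alpha\to V\otimes F$, whatever the sign of its determinant.

\medskip\noindent\emph{Case} (a).
The simple factors of $A$ are mutually orthogonal copies of $\R$ or $\mathbb C$. After rescaling the coordinate $z$ on a factor, the form there is $\pm z^2$, or $\operatorname{Re}(z^2)$ for a complex factor of a real algebra. We obtain
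a basis of $V_\alpha$ in which the form is diagonal with entries $\pm1$ and in which the matrix of $\theta$ is normal. As $V_\alpha$ is split, $V\otimes F$ has a basis with the same Gram matrix which is orthonormal for the standard
hermitian product. So we may take $\Theta$ normal. The euclidean length of \eqref{chart} is then $|a_0|\prod_i(1+|\theta_i|^2)^{1/2}$, where the $\theta_i$ are the roots of $f$. This is at most $2^m$ times the Mahler measure of $f$,
and (a) follows.

\medskip
From now on $v$ is finite, and we write $\cO$ for $\cO_v$. We begin by moving a suitable point to infinity. There is a $c\in\cO$ with $|f(c)|_v\geq|f|_v/C$, where $C$ depends only on $v$ and $n$. This follows from interpolation at
$0,1,\dots,n$. If $q_v>n$ we interpolate at $n+1$ incongruent points instead and get $C=1$. Put
\[
\tilde f(x)=x^nf(c+1/x),\qquad\tilde\theta=(\theta-c)^{-1}.
\]
Then $\tilde f$ has leading coefficient $f(c)$ and root $\tilde\theta$, and $|\tilde f|_v=|f|_v$.

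The substitution $\tilde x=1/(x-c)$ identifies $C_f$ with $C_{\tilde f}$. For a divisor $\fd$ as in (D2) which also avoids $x=c$, the values $(\tilde x-\tilde\theta)(\fd)$ and $(x-\theta)(\fd)$ differ by a factor in $F^*$. Moreover
$\tilde f'(\tilde\theta)=-\tilde\theta^{\,n-2}f'(\theta)$, and $n-2$ is even. So the spaces $V_\alpha$ formed with $f$ and with $\tilde f$ are related by an $A$-linear similitude. With $\tilde\Theta=(\Theta-c)^{-1}$ the vector \eqref{chart}
equals
\[
f(c)\,(\tilde\Theta e_1,\,e_1+c\tilde\Theta e_1)\wedge\dots\wedge(\tilde\Theta e_n,\,e_n+c\tilde\Theta e_n).
\]
Thus it suffices to make $\tilde\Theta$ bounded, and integral if $v\notin S_0$. We drop the tildes, and so assume that $|f/a_0|_v\leq C$.

\medskip\noindent\emph{Case} (b).
Here $\alpha=1$. The Gram matrix $(\ell(\theta^{i+j}))_{0\leq i,j<n}$ has zeros above the antidiagonal and ones on it. Its other entries are polynomials over $\Z$ in the $a_i/a_0$. So it can be transformed into the Gram matrix of $V$ by a
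matrix of determinant $\pm1$ whose entries are polynomials over $\Z[1/2]$ in the $a_i/a_0$. The entries of $\Theta$ are then such polynomials as well, and (b) follows.

\medskip\noindent\emph{Case} (c).
Now $f\in\cO[x]$ and $2a_0$ is a unit. It is enough to find a $\theta$-stable lattice in $A$ which is self-dual for some multiple of the form of $V_\alpha$. Indeed $v$ is odd, so every self-dual lattice in a split space is isometric to the
standard lattice of $V\otimes F$. Lattices of this kind are also constructed in \cite{BG,SW,BSS}. We give a direct argument.

Let $\alpha=(x-\theta)(\fd)$, and let $\rho$ be as in the proof of Lemma \ref{split}. The divisor $\fd$ defines a fractional ideal $\mathcal I_F$ of $F[x,y]/(y^2-f)$ with norm $\rho F[x]$. Choose a finitely generated
$\cO[x,y]$-submodule which spans $\mathcal I_F$ over $F$, and let $\mathcal I\subseteq\mathcal I_F$ be its double dual as an $\cO[x]$-module. A reflexive module over a regular ring of dimension two is projective, and projective $\cO[x]$-modules
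are free by Seshadri's theorem \cite{Se}. So $\mathcal I$ has a basis $b_1,b_2$. It is stable under $y$, which acts with trace zero. Hence
\[
yb_1=P_1b_1+P_0b_2,\qquad yb_2=P_2b_1-P_1b_2,\qquad P_1^2+P_0P_2=f
\]
with $P_0,P_1,P_2\in\cO[x]$.

Since $b_2=b_1(y-P_1)/P_0$, the norm of $\mathcal I_F$ is generated by $b_1\bar b_1/P_0$, where the bar denotes $y\mapsto-y$. So there is a $c_0\in F^*$ with
\[
b_1\bar b_1=c_0\rho P_0,\qquad b_2\bar b_1=c_0\rho\,(y-P_1),\qquad b_2\bar b_2=-c_0\rho P_2 .
\]
As $\fd$ avoids $y=0$, evaluation at $(x,y)=(\theta,0)$ defines a map $\operatorname{ev}:\mathcal I/y\mathcal I\to A$. Its image $\Gamma$ is a $\theta$-stable lattice of rank $n$. Identify $\bigwedge^2\mathcal I$ with $\cO[x]$ by
$b_1\wedge b_2=1$. The three identities above then say that
\begin{equation}\label{pairing}
\frac{\operatorname{ev}(b)\operatorname{ev}(b')}{c_0\alpha}=(b\wedge yb')(\theta)\qquad(b,b'\in\mathcal I).
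\end{equation}
In particular the form $\ell(zw/(c_0\alpha))$ is integral on $\Gamma$.

Let $\mathbb F$ be the residue field and put $\mathcal I_0=\mathcal I\otimes_{\cO}\mathbb F$. The determinant of $y$ is $-f$, so $\mathcal I_0/y\mathcal I_0$ has dimension $n$. The $\cO$-module $\mathcal I/y\mathcal I$ is finitely generated, since $f$
kills it. By Nakayama's lemma it is generated by $n$ elements, and therefore $\operatorname{ev}$ is an isomorphism onto $\Gamma$.

Suppose $b\in\mathcal I_0$ lies in the radical of the reduced form. The pairing $\ell(zw)$ is perfect on $\mathbb F[x]/(f)$. So \eqref{pairing}, which is symmetric in $b$ and $b'$, shows that $f$ divides $b'\wedge yb$ for all $b'\in\mathcal I_0$. Hence
$yb\in f\mathcal I_0=y^2\mathcal I_0$, that is $b\in y\mathcal I_0$. Thus $\Gamma$ is self-dual for $\ell(zw/(c_0\alpha))$. It follows that $\alpha^{-1}\Gamma$ is $\theta$-stable and self-dual for $c_0^{-1}\ell(\alpha zw)$. This proves (c).
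\qed

\end{document}
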